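\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{prob}[prop]{Problem}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}

\newcommand{\partn}[1]{\smallskip\noindent\textbf{#1.}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\OC}{\mathcal{O}_C}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\md}[1]{\ \mathrm{mod}\ #1}

\begin{document}

\title[Irrationally indifferent germs in positive characteristic]{Analytic classification of irrationally indifferent germs in positive characteristic}
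\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify up to analytic conjugacy the germs in one variable with an irrationally indifferent fixed point, over a complete and algebraically closed ultrametric field of characteristic~$p$.
Germs with the same multiplier are formally conjugate, and the obstructions to convergence turn out to live in characteristic zero.
A complete system of invariants consists of a number~$m$, which is infinite exactly for linearizable germs, and an element~$\kappa$ of the degree~$m$ extension of Fontaine's ring~$B_{\mathrm{dR}}^+$.
Every~$m$ and every finite jet of~$\kappa$ occur.
We also determine the centralizer of every such germ, and bound~$m$ by the lower ramification numbers of the reduction.
The invariants are obtained by renormalizing a lift of the germ to the Witt vectors.
\end{abstract}

\maketitle

\section{Introduction}

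A convergent power series $f(z)=\lambda z+\cdots$, with $|\lambda|=1$ and $\lambda$ not a root of unity, is formally conjugate to its linear part.
Over the complex numbers the conjugacy converges for every~$f$ precisely when~$\lambda$ satisfies Bruno's condition~\cite{Yoc}.
Over an ultrametric field of characteristic zero it always converges~\cite{HY}.
In characteristic~$p$, the identity $\lambda^{p^n}-1=(\lambda-1)^{p^n}$ makes Bruno's condition fail as soon as there is a single small divisor, and Herman conjectured that a typical germ is then not linearizable~\cite{Her}.
Lindahl found both non-linearizable and linearizable families~\cite{Lin04,Lin10}, and Ren gave a general sufficient condition for divergence~\cite{Ren}.
On the other hand, Lindahl and Rivera-Letelier proved that the origin is always isolated as a periodic point~\cite[Corollary~1.1]{LRL}.
So small cycles, the obstruction found by Yoccoz for complex quadratic polynomials, never occur.
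This leaves two questions: what does obstruct linearization, and how do non-linearizable germs differ from each other?

In this paper we answer both, by giving a complete system of invariants for analytic conjugacy (Theorem~\ref{t:A} in~\S\ref{ss:classification}).
The cycles that are missing in characteristic~$p$ reappear when the germ is lifted to the Witt vectors, and the invariants record their asymptotic number and multiplier.
It follows that a non-linearizable germ has, up to finite index, no symmetries other than its $p$-adic iterates (Theorem~\ref{t:B} in~\S\ref{ss:centralizers}).
It also follows that a germ whose reduction has lower ramification numbers~$O(p^n)$ is never linearizable (Theorem~\ref{t:C} in~\S\ref{ss:ramification}).

We now state these results precisely.

\subsection{The invariants}
\label{ss:invariants}
Throughout, $K$ is an algebraically closed field of characteristic~$p>0$, complete for a non-trivial ultrametric norm, with ring of integers~$\OK$.
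A \emph{germ} is a convergent series $f(z)=\lambda z+\cdots$ over~$K$ with $\lambda\neq0$, and $\lambda$ is its \emph{multiplier}.
We write~$f^{\circ n}$ for iterates, $f^{-1}$ for the inverse under composition, and~$f^n$ for powers.
Fix~$\lambda$ of norm~$1$ that is not a root of unity.
If its reduction has infinite order, there are no small divisors and every germ of multiplier~$\lambda$ is linearizable~\cite{HY}.
So we assume that the reduction of~$\lambda$ has finite order~$q$.

Let~$A$ be the ring of Witt vectors of~$\OK$, with Frobenius~$\varphi$ and Teichm\"uller map~$[\cdot]$, and put
$$ \mu:=[\lambda^q]-1 \quad\text{and}\quad \xi:=\mu/\varphi^{-1}(\mu). $$
The $\xi$-adic completion~$B$ of~$A[1/p]$ is Fontaine's ring~$B_{\mathrm{dR}}^+$.
It is a complete discrete valuation ring with uniformizer~$\mu$, whose residue field~$C$ is algebraically closed and of characteristic zero.
For $m\ge1$, let $B_m:=B[\mu^{1/m}]$ and denote by~$\fm_m$ its maximal ideal.

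Suppose $q=1$; the general case reduces to this one, see~\S\ref{ss:q}.
Given a germ~$f$ of multiplier~$\lambda$, lift it to a series~$\bF$ over~$A$ with multiplier~$[\lambda]$, after a preliminary change of coordinates.
The multiplier of~$\varphi^{-n}(\bF)$ is, modulo~$\xi$, a root of unity of order~$p^n$.
So~$\varphi^{-n}(\bF)$ has a formal symmetry of order~$p^n$ over~$B$, and the quotient by this symmetry is a series with multiplier~$[\lambda]$.
We show in~\S\ref{s:renormalization} that, in suitable coordinates, these quotients converge $p$-adically to a series
$$ \Phi_f(W)=[\lambda]W+\cdots \quad\text{in } B[[W]]. $$
Modulo~$\xi$ this series is tangent to the identity.
Define~$m(f)$ in $\{1,2,\ldots,+\infty\}$ so that $m(f)+1$ is the multiplicity of its fixed point at the origin.
If $m=m(f)$ is finite, then~$\Phi_f$ has~$m$ nonzero fixed points in~$\fm_m$, permuted transitively by the automorphisms of~$B_m$ over~$B$.
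Let~$\kappa(f)$ be the multiplier of one of them.
It belongs to $1-m\mu+\mu\fm_m$, and we consider it up to these automorphisms.

\subsection{Analytic classification}
\label{ss:classification}
The following is our main result.

\begin{theoalph}
\label{t:A}
For germs of multiplier~$\lambda$, the following properties hold.
\begin{enumerate}
\item[1.] A germ~$f$ is analytically linearizable if and only if $m(f)=+\infty$.
\item[2.] Two non-linearizable germs~$f$ and~$g$ are analytically conjugate if and only if
$$ m(f)=m(g) \quad\text{and}\quad \kappa(f)=\kappa(g). $$
\item[3.] For all integers $m,\ell\ge1$ and every~$\kappa$ in $1-m\mu+\mu\fm_m$, there is a germ~$f$ such that $m(f)=m$ and $\kappa(f)\equiv\kappa\md{\fm_m^\ell}$.
\end{enumerate}
\end{theoalph}

Thus the \emph{analytic} classification over~$K$ is governed by a \emph{formal} classification in characteristic zero, see Theorem~\ref{t:D} in~\S\ref{s:convergence}.
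By part~3, for each~$m$ the conjugacy classes depend on infinitely many parameters in~$C$.
We do not determine the exact range of~$\kappa$.
The coefficients of~$\Phi_f$ lie in the subring~$\cA$ of~$B$ defined in~\S\ref{ss:rings}, and we do not know whether this is the only constraint.

\begin{prob}
For $q=1$, is every series $[\lambda]W+\cdots$ in~$\cA[[W]]$ conjugate over~$B$ to some~$\Phi_f$?
\end{prob}

\subsection{Centralizers}
\label{ss:centralizers}
A germ commuting with~$f$ is determined by its multiplier.
So the centralizer of~$f$ is identified with a subgroup~$\operatorname{Cent}(f)$ of~$K^*$, which equals~$K^*$ if~$f$ is linearizable.
Let~$\overline{\lambda^{\Z}}$ be the closure of the group generated by~$\lambda$.
It is isomorphic to $\Z/q\Z\times\Z_p$, and corresponds to the limits of iterates of~$f$.

\begin{theoalph}
\label{t:B}
If~$f$ is not linearizable, then~$\operatorname{Cent}(f)$ contains~$\overline{\lambda^{\Z}}$ and the quotient is a finite cyclic group.
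Its order is the number of automorphisms of~$B_{m(f)}$ over~$B$ that fix~$\kappa(f)$, so it divides~$m(f)$.
\end{theoalph}

In particular, $f$ is linearizable whenever it commutes with a germ whose multiplier has no positive power in~$\overline{\lambda^{\Z}}$.
No arithmetic condition is needed.
By contrast, P\'erez-Marco constructed commuting non-linearizable complex germs with independent multipliers~\cite{Per95}.

\subsection{Lower ramification numbers}
\label{ss:ramification}
Suppose~$f$ has coefficients in~$\OK$, and let~$\widetilde f$ be its reduction.
The \emph{lower ramification number}~$i_n$ is the order at~$0$ of $\widetilde f^{\circ qp^n}(z)/z-1$.
Following~\cite{LRL}, $\widetilde f$ is \emph{minimally ramified} if $i_n=q(1+p+\cdots+p^n)$ for all~$n$.

\begin{theoalph}
\label{t:C}
If~$f$ has coefficients in~$\OK$ and every~$i_n$ is finite, then
$$ m(f)\le\liminf_{n\to+\infty}\frac{i_n-i_{n-1}}{qp^n}. $$
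In particular, $f$ is not linearizable if $i_n=O(p^n)$.
\end{theoalph}

\begin{coro}
If~$\widetilde f$ is minimally ramified, then $m(f)=1$, the germ~$f$ is not linearizable, and $\operatorname{Cent}(f)=\overline{\lambda^{\Z}}$.
\end{coro}

For odd~$p$ the corollary applies to every polynomial having an optimal cycle~\cite[Theorem~B]{LRL}.
It also applies to $\lambda z+z^2$ when~$p$ is odd and $q=1$~\cite[Proposition~4.4]{LRL}, whose non-linearizability is due to Lindahl~\cite{Lin04}.
Theorem~\ref{t:C} also covers $\lambda zS(z)^p$, for every non-constant polynomial~$S$ with $S(0)=1$.
Indeed, after rescaling~$i_0$ is finite and divisible by~$p$, so $i_n=p^ni_0$ by~\cite[Lemma~3.6]{LRL}.
For $\lambda z+az^{p+1}$, non-linearizability was proved for $q=1$ and conjectured for every~$q$ in~\cite{Lin10}.

\subsection{Related work}
Analytic classifications are known for superattracting germs in characteristic~$p$~\cite{Rug}, and for ultrametric germs tangent to the identity in characteristic zero~\cite{JS}.
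Our proof borrows several ideas.
Reading properties of a series in characteristic~$p$ from the cycles of a lift is Lubin's idea~\cite{Lub}, further developed in~\cite{LRL}.
The renormalization is a nonlinear analog of Coleman's norm operator~\cite{Col}, and uses the iterative logarithm of~\cite{Riv}.
That an automorphism in characteristic~$p$ can encode an object of characteristic zero was discovered by Wintenberger~\cite{Win}.
Section~\ref{s:formal} is a version over~$B$ of the formal classification of unfoldings of parabolic points~\cite{MRR,Rib}.
Finally, bounding a conjugacy by removing its poles in a parameter imitates the use of the maximum principle in small divisor problems, as in~\cite{Yoc,Per01}.

\subsection{Organization}
After some preliminaries in~\S\ref{s:preliminaries}, we classify formal series over~$B$ in~\S\ref{s:formal}.
In~\S\ref{s:renormalization} we construct~$\Phi_f$.
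In~\S\ref{s:convergence} we prove the convergence criterion, Theorem~\ref{t:D}, and deduce Theorem~\ref{t:B} and parts~1 and~2 of Theorem~\ref{t:A}.
Theorem~\ref{t:C} is proved in~\S\ref{s:ramification}, and part~3 of Theorem~\ref{t:A} in~\S\ref{s:realization}.

\section{Preliminaries}
\label{s:preliminaries}
In this section we fix notation, reduce to the case $q=1$, and introduce the ring over which we renormalize.

\subsection{Formal conjugacies}
Let~$R$ be a domain, $a$ a unit of~$R$ that is not a root of unity, and~$F$, $G$ in $aZ+Z^2R[[Z]]$.
For each nonzero~$\beta$ in the fraction field of~$R$, there is a unique series $h=\beta Z+\cdots$ over that field with $h\circ F=G\circ h$.
It is the \emph{formal conjugacy from~$F$ to~$G$ with multiplier~$\beta$}.
We say~$F$ and~$G$ are \emph{strictly conjugate over~$R$} if for $\beta=1$ it has coefficients in~$R$.
For $\beta=1$, write $h=Z+\sum h_kZ^{k+1}$ and let~$h_{<k}$ be its truncation in degree~$k$.
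Then
\begin{equation}
\label{e:recursion}
a(1-a^k)h_k=\text{the coefficient of } Z^{k+1} \text{ in } h_{<k}\circ F-G\circ h_{<k}.
\end{equation}
In particular, if $F\equiv G\equiv Z\md{(a-1)}$, then
\begin{equation}
\label{e:divided}
h_1,\ldots,h_{k-1}\in R \quad\text{implies}\quad (1+a+\cdots+a^{k-1})h_k\in R.
\end{equation}
The \emph{rescaling} of~$F$ by~$\beta$ is $F_{(\beta)}(Z):=\beta^{-1}F(\beta Z)$.

\begin{lemm}
\label{l:normal form}
Let $Q\ge1$ be an integer, and let~$\eta$ in~$\OK$ satisfy $|\eta|\le|\lambda^k-1|$ for all~$k$ not divisible by~$Q$.
Then every~$f$ in $\lambda z+\eta z^2\OK[[z]]$ is strictly conjugate over~$\OK$ to a series $\lambda zU(z^Q)$, with~$U$ in $1+\eta z\OK[[z]]$.
\end{lemm}
\begin{proof}
Put $f=\lambda z+f_1$.
The series $z+u$ conjugates~$f$ to $\lambda z+g_1$ if and only if
$$ u(\lambda z)-\lambda u(z)-g_1(z)=\bigl(g_1(z+u)-g_1(z)\bigr)-\bigl(u(\lambda z+f_1)-u(\lambda z)\bigr)-f_1(z). $$
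The coefficient of~$z^{k+1}$ on the right involves only lower coefficients of~$u$ and~$g_1$.
It is in~$\eta\OK$ if those of~$u$ are in~$\OK$ and those of~$g_1$ are in~$\eta\OK$.
Solve inductively for the coefficient of~$g_1$ when $Q\mid k$, and for that of~$u$ otherwise, setting the other one equal to~$0$.
\end{proof}

\subsection{Reduction to the case $q=1$}
\label{ss:q}
By Lemma~\ref{l:normal form} with $Q=q$ and $\eta=1$, every germ of multiplier~$\lambda$ is analytically conjugate to one of the form $f(z)=\lambda zU(z^q)$.
Put $f^\natural(y):=\lambda^qyU(y)^q$; every germ of multiplier~$\lambda^q$ arises in this way.
By uniqueness, a formal conjugacy between two such germs~$f$ and~$g$ commutes with the rotation of order~$q$, so it has the form $bzV(z^q)$.
Then $b^qyV(y)^q$ is a formal conjugacy from~$f^\natural$ to~$g^\natural$, and one converges if and only if the other does, because $p\nmid q$.
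Passing from~$f$ to~$f^\natural$ divides each~$i_n$ by~$q$.
Finally, $\overline{\lambda^{\Z}}$ is the preimage of~$\overline{\lambda^{q\Z}}$ under $b\mapsto b^q$.
So we define $m(f):=m(f^\natural)$ and $\kappa(f):=\kappa(f^\natural)$, and it suffices to prove the theorems for~$f^\natural$.

From now on $q=1$, and we put $t:=\lambda-1$ and $\varpi:=t^{(p-1)/p}$.

\subsection{Period rings}
\label{ss:rings}
Put $\Lambda:=[\lambda]$ and $\Lambda_n:=[\lambda^{1/p^n}]$, so that $\xi=1+\Lambda_1+\cdots+\Lambda_1^{p-1}$.
This element is the sum of~$[\varpi]$ and~$p$ times a unit of~$A$.
We use the following facts, see~\cite[Chapter~2]{FF} and~\cite{Fon}.
The ring~$A$ is a local domain contained in~$B$.
The quotient~$A/\xi A$ is the ring of integers~$\OC$ of a complete and algebraically closed field~$C$ of characteristic zero, the residue field of~$B$.
Denote by $\theta\colon B\to C$ the projection.
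The map $b\mapsto b^\sharp:=\theta([b])$ is a surjective homomorphism $K^*\to C^*$ with kernel~$\lambda^{\Z_p}$.
It preserves the suitably normalized norms, and identifies~$\OK/\varpi$ with~$\OC/p$.
The element~$\theta(\Lambda_n)$ is a root of unity of order~$p^n$.

Let~$\cA$ be the $p$-adic completion of $A[X]/\langle p^3X-\xi\rangle$.
Since $p^3X-\xi$ is nonzero modulo~$p$, this ring has no $p$-torsion, and $\cA/p\cA=(\OK/\varpi)[X]$.
So~$X$ is not a zero divisor in~$\cA/p\cA$, nor in~$\cA$, and $\cA/X\cA=\OC$.
Hence~$\cA/X^j\cA$ has no $p$-torsion and embeds in~$B/\xi^jB$.
The intersection of the ideals~$X^j\cA$ is contained in~$p$ times itself, so it is zero.
Thus~$\cA$ is a subring of~$B$.
The quotient~$[\varpi]/p$ is a unit of~$\cA$, and $x:=\xi/[\varpi]^3$ is a unit multiple of~$X$.
We have
\begin{equation}
\label{e:x}
\cA=A+x\cA \quad\text{and}\quad \cA\cap\xi B=x\cA.
\end{equation}

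For a rational $r\ge0$, congruence \emph{modulo~$p^r$} means modulo~$[\varpi^r]\cA$.
We use this for series, and for $\cA$-linear operators on~$\cA[[Z]]$.
Put
$$ e_n:=\frac{p^{1-n}}{p-1} \quad\text{and}\quad c:=3+e_1\le4, $$
so that $t^{1/p^n}=\varpi^{e_n}$.
Then $\Lambda_n\equiv1\md{p^{e_n}}$ for $n\ge1$, and $\Lambda_1-1$ is a unit multiple of~$[\varpi^{e_1}]$.
(For $p=2$, use $\Lambda_1-1=\xi-2$.)
So $\mu=\xi(\Lambda_1-1)$ is a unit multiple of~$[\varpi^c]x$.

For $r>e_1$, the logarithm and the exponential are inverse bijections between series, or operators, congruent to~$1$ and to~$0$ modulo~$p^r$, and they preserve congruences.
Hence $\Lambda^k-1$ is a unit multiple of~$k\mu$, and
$$ \zeta:=\Lambda_1\exp(-p^{-1}\log\Lambda) $$
is a root of unity of order~$p$ in~$\cA$, congruent to~$1$ modulo~$p^{e_1}$.
We use the following without comment.
For $d\ge1$, raising to the power~$p$ turns a congruence modulo~$p^d$ into one modulo~$p^{d+1}$.
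For $d>e_1$, a series in $1+Z\cA[[Z]]$ whose $p$-th power is~$1$ modulo~$p^{d+1}$ is~$1$ modulo~$p^d$.
Also, a series in $1+p^{d+1}Z\cA[[Z]]$ has a $p$-th root in $1+p^dZ\cA[[Z]]$.

Finally, let $\iota_n\colon A[1/[\varpi]]\to B$ be~$\varphi^{-n}$ followed by the inclusion.
It acts on series coefficientwise, and $\iota_n(\Lambda)=\Lambda_n$.

\section{Formal classification in characteristic zero}
\label{s:formal}
Here we classify the series~$\Phi$ in $\Lambda W+W^2B[[W]]$ up to conjugacy over~$B$.
Put $\Delta_\Phi:=(\Phi-W)/W$, and let~$m(\Phi)$ be the order of~$\theta(\Delta_\Phi)$.
Suppose $m=m(\Phi)$ is finite.
Since $\Delta_\Phi(0)=\mu$, the series~$\Delta_\Phi$ is a unit times an Eisenstein polynomial of degree~$m$.
So $X_\Phi:=B[[W]]/\langle\Delta_\Phi\rangle$ is a discrete valuation ring with uniformizer~$W$.
It is isomorphic to~$B_m$, because~$C$ is algebraically closed of characteristic zero.
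Let~$\kappa_\Phi$ be the image in~$X_\Phi$ of~$\Phi'$, which is also that of $1+W\Delta_\Phi'$.
If~$a$ is the coefficient of~$W^m$ in~$\Delta_\Phi$, then in~$X_\Phi$ we have $\mu\equiv-aW^m$ and $W\Delta_\Phi'\equiv maW^m$ modulo~$W^{m+1}$.
So $\kappa_\Phi\equiv1-m\mu\md{\mu W}$.

\begin{prop}
\label{p:formal}
Let~$\Phi$ and~$\Gamma$ be in $\Lambda W+W^2B[[W]]$.
\begin{enumerate}
\item[1.] The number~$m(\Phi)$ is invariant under conjugacy over~$B$.
It is infinite if and only if~$\Phi$ is strictly conjugate over~$B$ to~$\Lambda W$.
\item[2.] Suppose $m(\Phi)=m(\Gamma)<+\infty$, and let~$\beta$ be a unit of~$B$.
The formal conjugacy from~$\Phi$ to~$\Gamma$ with multiplier~$\beta$ has coefficients in~$B$ if and only if there is a $B$-algebra isomorphism $\alpha\colon X_\Gamma\to X_\Phi$ with $\alpha(\kappa_\Gamma)=\kappa_\Phi$ and $\alpha(W)\equiv\beta W\md{W^2}$.
\end{enumerate}
\end{prop}

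The proof comes after a lemma, which is used again in~\S\ref{s:convergence}.

\begin{lemm}
\label{l:second order}
Let $n\ge0$ and $N:=p^n$.
Let~$F$ be in $\Lambda_nZ+Z^2B[[Z]]$, and put $\Delta:=(F^{\circ N}-Z)/Z$.
Then every series congruent to~$F$ modulo $Z^2\Delta^2B[[Z]]$ is strictly conjugate to~$F$ over~$B$.
\end{lemm}
\begin{proof}
Let~$I$ be the ideal generated by~$Z\Delta^2$, and let $G=F+E$ with~$E$ in~$Z^kI$ and $k\ge1$.
It suffices to find~$u$ in $Z^{k+1}\Delta B[[Z]]$ such that $h:=Z+u$ satisfies $G\circ h\equiv h\circ F\md{Z^{k+1}I}$.
Indeed, then $h^{-1}\circ G\circ h\equiv F\md{Z^{k+1}I}$, and the successive conjugacies converge $Z$-adically.
For such~$u$, both~$u^2$ and~$uE'$ are in~$Z^{k+1}I$, so
\begin{equation}
\label{e:homological}
G\circ h-h\circ F\equiv E+F'u-u\circ F\md{Z^{k+1}I}.
\end{equation}

Put $D:=Z\Delta$.
Since~$F$ commutes with $Z+D$, we have $D\circ F\equiv F'D\md{D^2}$; in particular~$\Delta$ divides $\Delta\circ F$.
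The series $w:=\prod_{j=0}^{N-1}F^{\circ j}$ satisfies $w\circ F=w(1+\Delta)$.
For~$\gamma$ in~$B$, take
$$ u:=\gamma Z^{k+1}\Delta^2 \text{ if } N\nmid k, \qquad u:=\gamma w^{k/N}D \text{ if } N\mid k. $$
By these identities, in both cases $F'u-u\circ F$ is in~$Z^kI$.
Its coefficient of~$Z^{k+1}$ is $\Lambda_n(1-\Lambda_n^k)$ times that of~$u$.
Now $1-\Lambda_n^k$ is a unit of~$B$ in the first case and a uniformizer in the second, and $\Delta(0)=\mu$.
So in both cases this coefficient is a unit multiple of~$\gamma\mu^2$.
The coefficient of~$Z^{k+1}$ in~$E$ is in~$\mu^2B$, so we can choose~$\gamma$ to cancel it.
Then the right side of~\eqref{e:homological} is in~$Z^{k+1}I$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:formal}]
If~$\Psi$ conjugates~$\Phi$ to~$\Gamma$ over~$B$, then $\Delta_\Gamma\circ\Psi$ is a unit multiple of~$\Delta_\Phi$.
By the chain rule, $\Gamma'\circ\Psi\equiv\Phi'\md{\Delta_\Phi}$.
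This gives the invariance of~$m$, and the isomorphism $W\mapsto\Psi$ required in part~2.
If $m(\Phi)=+\infty$, then $\Phi\equiv W\md{\mu}$, and~$\Phi$ is linearizable over~$B$ by~\eqref{e:divided}.
This proves part~1.

Let~$\alpha$ be as in part~2, and choose~$u$ in~$B[[W]]$ so that~$Wu$ represents~$\alpha(W)$.
Then $u(0)\equiv\beta\md{\mu}$, so by adding a multiple of~$\Delta_\Phi$ we can assume $u(0)=\beta$.
Conjugating~$\Gamma$ by~$Wu$, we are reduced to the case where $\beta=1$, $\Delta_\Gamma=y\Delta_\Phi$ for some series~$y$, and $\kappa_\Gamma=\kappa_\Phi$.
Comparing constant terms gives $y(0)=1$.
The equality of multipliers says that $(y-1)W\Delta_\Phi'$ vanishes in the domain~$X_\Phi$, in which $W\Delta_\Phi'\neq0$.
So $y-1$ is divisible by~$\Delta_\Phi$, and therefore by~$W\Delta_\Phi$.
Thus $\Gamma\equiv\Phi\md{W^2\Delta_\Phi^2}$, and Lemma~\ref{l:second order} applies with $n=0$.
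\end{proof}

\section{Renormalization}
\label{s:renormalization}
In~\S\ref{ss:operator} we define the quotient by a symmetry of order~$p$, and show that it contracts by the factor~$|p|$.
In~\S\ref{ss:limit} we iterate it to construct~$\Phi_f$.

\subsection{The renormalization operator}
\label{ss:operator}
For $n\ge0$, let~$\cC_n$ be the set of~$F$ in $\Lambda_nZ+Z^2\cA[[Z]]$ such that
$$ F\equiv Z\md{p^{e_n}} \quad\text{and}\quad F^{\circ p^n}\equiv Z\md{p^{e_0+1/2}}. $$
This set is closed, and stable under strict conjugacy over~$\cA$ and under rescaling by nonzero elements of~$\cA$.
It contains every series with multiplier~$\Lambda_n$ that is congruent modulo~$p^3$ to one of its elements.

\begin{prop}
\label{p:operator}
Let $n\ge1$.
For each~$F$ in~$\cC_n$ there is a series~$H_F$ in $Z+Z^2\cA[[Z]]$ such that $\widehat F:=H_F\circ F\circ H_F^{-1}$ has the form~$ZU(Z^p)$, and such that
$$ \cR F(W):=WU(W)^p $$
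is in~$\cC_{n-1}$.
Moreover, for~$F$ and~$G$ in~$\cC_n$ the following properties hold.
\begin{enumerate}
\item[1.] If $F\equiv G\md{p^d}$ with $d\ge1$, then $H_F\equiv H_G\md{p^{d-1}}$ and $\cR F\equiv\cR G\md{p^{d+1}}$.
\item[2.] If~$F$ commutes with~$\zeta Z$, then $H_F=Z$.
If $H_F\circ G\circ H_F^{-1}$ commutes with~$\zeta Z$, then $H_G=H_F$.
\item[3.] If~$F$ and~$G$ are strictly conjugate over~$\cA$, then so are~$\cR F$ and~$\cR G$.
If $F\equiv G\md{Z^{pk+2}}$, then $\cR F\equiv\cR G\md{W^{k+2}}$.
For $\beta\neq0$ in~$\cA$ we have $\cR(F_{(\beta)})=(\cR F)_{(\beta^p)}$.
\end{enumerate}
\end{prop}

The proof uses the following estimate.
We write~$T_F$ for the operator $g\mapsto g\circ F$ on~$\cA[[Z]]$.
Note that $F\equiv G$ and $T_F\equiv T_G$ are equivalent modulo every~$p^d$.

\begin{lemm}
\label{l:powers}
Let $n\ge1$, and let~$T$, $T'$ be operators congruent to~$1$ modulo~$p^{e_n}$, with $T\equiv T'\md{p^d}$.
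Then for $0\le i\le n$,
$$ T^{p^i}\equiv1\md{p^{e_{n-i}}} \quad\text{and}\quad T^{p^i}\equiv T'^{\,p^i}\md{p^{d+e_{n-i}-e_n}}. $$
\end{lemm}
\begin{proof}
Suppose $D\equiv D'\equiv0\md{p^e}$ and $D\equiv D'\md{p^r}$, with $(p-1)e\le1$.
Then $D^j\equiv D'^j\md{p^{r+(j-1)e}}$.
By the binomial formula, $(1+D)^p$ is congruent to~$1$ modulo~$p^{pe}$, and to $(1+D')^p$ modulo $p^{r+(p-1)e}$.
Apply this successively with $e=e_n,\ldots,e_1$, using $pe_j=e_{j-1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:operator}]
Put $N:=p^n$ and $T:=T_F$.
Since $e_0=1+e_1$, the operator $M:=p^{-1}\log T^N$ is~$0$ modulo~$p^{e_1+1/2}$.
So we can define
$$ \Sigma:=T^{N/p}\exp(-M), $$
and $\Sigma\equiv1\md{p^{e_1}}$ by Lemma~\ref{l:powers}.
Let~$h$ be the formal conjugacy from~$F$ to~$\Lambda_nZ$ with multiplier~$1$.
Modulo any power of~$Z$, the series~$h^k$ form a basis of eigenvectors of~$T$ over the fraction field, with eigenvalues~$\Lambda_n^k$.
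Hence $\Sigma(h^k)=\zeta^kh^k$.
That is, $\Sigma=T_\sigma$, where~$\sigma$ is the unique series with multiplier~$\zeta$ that commutes with~$F$.
With $D:=\zeta^{-1}\Sigma-1$, put
$$ \Pi:=\frac1p\sum_{j=0}^{p-1}(\zeta^{-1}\Sigma)^j=\sum_{j=1}^{p}\frac1p\binom pjD^{j-1}, \qquad H_F:=\Pi(Z)=\frac1p\sum_{j=0}^{p-1}\zeta^{-j}\sigma^{\circ j}. $$
As $D\equiv0\md{p^{e_1}}$ and $(p-1)e_1=1$, the operator~$\Pi$ preserves~$\cA[[Z]]$.
So~$H_F$ is in $Z+Z^2\cA[[Z]]$, and $H_F\circ\sigma=\zeta H_F$.
Thus~$\widehat F$ commutes with~$\zeta Z$, and has the form~$ZU(Z^p)$.

From $U\equiv1\md{p^{e_n}}$ we get $U^p\equiv1\md{p^{e_{n-1}}}$.
From $T^{N/p}\equiv\Sigma\md{p^{e_1+1/2}}$ we get $\widehat F^{\circ N/p}\equiv\zeta Z$ to the same modulus.
Taking $p$-th powers, $(\cR F)^{\circ N/p}\equiv W\md{p^{e_0+1/2}}$.
So~$\cR F$ is in~$\cC_{n-1}$.

\partn{1}
Use primes for the objects attached to~$G$.
By Lemma~\ref{l:powers}, both $T^{N/p}\equiv T'^{N/p}$ and $M\equiv M'$ hold modulo $p^{d+e_1-e_n}$.
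So the same is true of~$D$ and~$D'$.
The second formula for~$\Pi$ then gives $H_F\equiv H_G\md{p^{d-e_n}}$.
The operator $T_{\widehat F}-1$ is the conjugate of $T-1$ by~$T_{H_F}$, and $T-1\equiv0\md{p^{e_n}}$.
So the loss of~$e_n$ is recovered, and $\widehat F\equiv\widehat G\md{p^d}$.
Taking $p$-th powers gives $\cR F\equiv\cR G\md{p^{d+1}}$.

\partn{2}
The series~$H_F$ depends only on~$\sigma$.
In the first case $\sigma=\zeta Z$, and in the second~$\sigma$ commutes with~$G$.

\partn{3}
A strict conjugacy from~$\widehat F$ to~$\widehat G$ commutes with~$\zeta Z$, by uniqueness.
So it has the form~$ZV(Z^p)$, and~$WV(W)^p$ conjugates~$\cR F$ to~$\cR G$.
The other assertions hold because the construction of~$\sigma$ commutes with truncation and rescaling.
\end{proof}

The series~$H_F^p$ semiconjugates~$F$ to~$\cR F$.
Composing~$n$ of these, we obtain for each~$F$ in~$\cC_n$ a series~$\pi_F$ in $Z^{p^n}(1+Z\cA[[Z]])$ such that
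$$ \pi_F\circ F=\cR^nF\circ\pi_F. $$
Perturbations of~$\cR^nF$ lift through~$\pi_F$, at the cost of the same factor~$p^n$ that~$\cR^n$ gains.

\begin{lemm}
\label{l:lifting}
Let~$F$ be in~$\cC_n$, and let~$\Gamma$ in $\Lambda W+W^2\cA[[W]]$ satisfy $\Gamma\equiv\cR^nF\md{p^{n+4}}$.
Then there is~$F^*$ in $F+p^4Z^{p^n+1}\cA[[Z]]$ such that $\pi_F\circ F^*=\Gamma\circ\pi_F$.
\end{lemm}
\begin{proof}
Let~$G$ be in~$\cC_j$ with $j\ge1$, and let $G_1\equiv\cR G\md{p^{d+1}W^{k+1}}$, with $d\ge4$ and $k\ge1$.
Then $G_1=\cR G\cdot V^p$, with $V\equiv1\md{p^dW^k}$.
The series $H_G^{-1}\circ(\widehat G\cdot V(Z^p))\circ H_G$ is congruent to~$G$ modulo~$p^dZ^{pk+1}$, and~$H_G^p$ semiconjugates it to~$G_1$.
Apply this~$n$ times, starting with $k=1$.
\end{proof}

\subsection{The limit series}
\label{ss:limit}
For an integer $L\ge4$, call a germ \emph{$L$-prepared} if it has the form
$$ f(z)=\lambda zS(z)^{p^L}, \quad\text{with } S \text{ in } 1+\varpi z\OK[[z]]. $$
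We say \emph{prepared} for $4$-prepared; every $L$-prepared germ is prepared.
By Lemma~\ref{l:normal form} with $Q=p^4$ and $\eta=t^Q$, every germ has a rescaling that is strictly conjugate over~$\OK$ to a prepared germ.
A \emph{lift} of~$f$ is a series in $\Lambda Z+Z^2A[[Z]]$ that reduces to~$f$ modulo~$p$.
It is \emph{standard} if it equals $\Lambda Z\bS^{p^L}$, for some~$\bS$ in $1+ZA[[Z]]$ reducing to~$S$.

\begin{prop}
\label{p:limit}
Let~$f$ be $L$-prepared, $\bF$ a standard lift, and $F_n:=\iota_n\bF$.
\begin{enumerate}
\item[1.] For every $n\ge0$, the series~$F_n$ is in~$\cC_n$ and $F_n^{\circ p^n}\equiv Z\md{p^c}$.
Moreover, $\cR F_{n+1}\equiv F_n\md{p^{L+1}}$, and~$F_{n+1}$ is congruent modulo~$p^L$ to an element of~$\cC_{n+1}$ that commutes with~$\zeta Z$.
\item[2.] For every $j\ge0$ there is~$\Phi_f^j$ in~$\cC_j$ such that $\cR^{n-j}F_n\equiv\Phi_f^j\md{p^{L+1+n-j}}$ for all $n\ge j$.
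\item[3.] For every lift~$\bG$ of~$f$ and every $n\ge\max\{j,2\}$, the series~$\iota_n\bG$ is in~$\cC_n$ and $\cR^{n-j}\iota_n\bG\equiv\Phi_f^j\md{p^{1+n-j}}$.
\end{enumerate}
\end{prop}

In~$\Phi_f^j$ the superscript is an index.
By part~3, this series depends only on~$f$ and~$j$.
We define $\Phi_f:=\Phi_f^0$, and note that $\Phi_f=\cR^j\Phi_f^j$ and $\Phi_f\equiv W\md{p^c}$.
By part~3 of Proposition~\ref{p:operator}, for $b\neq0$ in~$\OK$ we have
\begin{equation}
\label{e:rescaling}
\Phi_{f_{(b)}}=(\Phi_f)_{([b])}.
\end{equation}

\begin{proof}
Put $S_n:=\iota_n\bS$ and
$$ E_{n+1}:=\Lambda_{n+1}Z\,S_n(Z^p)^{p^{L-1}}. $$
Then $E_{n+1}(Z)^p=F_n(Z^p)$.
Since $S_n(Z^p)\equiv S_{n+1}^p\md{p}$, we also have $E_{n+1}\equiv F_{n+1}\md{p^L}$.
From $f\equiv z\md{t}$ we get $F_n\equiv Z\md{p^{e_n}}$ for $n\ge1$.
From $S_0\equiv1\md{p}$ we get $F_0\equiv Z\md{p^c}$.

Suppose $F_n^{\circ p^n}\equiv Z\md{p^c}$.
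Then $F_n^{\circ p^{n+1}}\equiv Z\md{p^{c+1}}$, by the binomial formula for operators.
So the $p$-th power of $E_{n+1}^{\circ p^{n+1}}/(\Lambda Z)$ is~$1$ modulo~$p^{c+1}$, and $E_{n+1}^{\circ p^{n+1}}\equiv Z\md{p^c}$.
As $L\ge c$, the same holds for~$F_{n+1}$.
By induction, all the~$F_n$ and~$E_n$ are in~$\cC_n$.
Proposition~\ref{p:operator} gives $\cR E_{n+1}=F_n$, and then $\cR F_{n+1}\equiv F_n\md{p^{L+1}}$.
This proves part~1, and part~2 follows by contraction.

For part~3, note that $\iota_n\bG\equiv F_n\md{p}$.
By Lemma~\ref{l:powers}, their iterates of order~$p^n$ agree modulo $p^{1+e_0-e_n}$, and $e_n\le1/2$ for $n\ge2$.
So~$\iota_n\bG$ is in~$\cC_n$, and we conclude again by contraction.
\end{proof}

For an arbitrary germ~$f$, choose a prepared germ~$g$ analytically conjugate to it, and put $\Phi_f:=\Phi_g$, $m(f):=m(\Phi_g)$ and $\kappa(f):=\kappa_{\Phi_g}$.
The next section shows that the last two do not depend on~$g$.

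\section{Convergence of conjugacies}
\label{s:convergence}
This section is devoted to the following criterion.

\begin{theoalph}
\label{t:D}
Let~$f$ and~$g$ be prepared germs, and let~$b$ be in~$K^*$.
The formal conjugacy from~$f$ to~$g$ with multiplier~$b$ converges if and only if the formal conjugacy from~$\Phi_f$ to~$\Phi_g$ with multiplier~$[b]$ has coefficients in~$B$.
\end{theoalph}

The main step is to construct lifts of~$f$ and~$g$ that are strictly conjugate over~$B$ after applying each~$\iota_n$.
The formal conjugacy between these lifts then has no poles, and this forces it to be integral.
We carry this out in~\S\ref{ss:matching}, and complete the proof in~\S\ref{ss:proof D}.

\subsection{Matching lifts}
\label{ss:matching}
We first observe that a conjugacy over~$B$ is automatically bounded.

\begin{lemm}
\label{l:bounded}
Let~$\Phi$ and~$\Gamma$ in $\Lambda W+W^2\cA[[W]]$ be congruent to~$W$ modulo~$p^c$, and strictly conjugate over~$B$.
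Then their rescalings by~$[\varpi]^2$ are strictly conjugate over~$\cA$.
\end{lemm}
\begin{proof}
Let $h=W+\cdots$ be the formal linearization of~$\Phi$, and put $\tau:=\log\Lambda$, a unit multiple of~$[\varpi^c]x$.
The operators $\log T_\Phi$ and $\tau(h/h')\,d/dW$ both multiply~$h^k$ by~$k\tau$, so they are equal.
Applying them to~$W$ shows that $\tau h/h'$ has coefficients in~$[\varpi^c]\cA$.
So $Wh'/h=1+\sum a_kW^k$ with~$a_k$ in~$\cA[1/x]$, and $h=W\exp(\sum a_kW^k/k)$.
Since $p^{2k}/k$ is in~$p^2\Z_p$, the rescaling of~$h$ by~$[\varpi]^2$ has coefficients in~$\cA[1/x]$.
The same holds for~$\Gamma$.
So the rescaled conjugacy has coefficients in $\cA[1/x]\cap B$, which is~$\cA$ by~\eqref{e:x}.
\end{proof}

Put $\beta:=[\varpi]^{14}$ and $\cS:=A[[Z/\beta]]$, a subring of $A[1/[\varpi]][[Z]]$.

\begin{prop}
\label{p:matching}
Let~$\bF$ and~$\bG_0$ be standard lifts of prepared germs~$f$ and~$g$, with $\bG_0\equiv Z\md{\mu}$.
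Suppose~$\Phi_f$ and~$\Phi_g$ are strictly conjugate over~$\cA$.
Then there are series $\bG_1,\bG_2,\ldots$ with multiplier~$\Lambda$ such that for every $n\ge0$:
\begin{enumerate}
\item[(a)] $\bG_n/Z$ is in $1+\mu\cS$, and is congruent to~$\bG_0/Z$ modulo~$p\cS$;
\item[(b)] for $j>n$, the series $\iota_j\bG_n-\iota_j\bG_0$ is in~$p^4\cA[[Z]]$;
\item[(c)] for $1\le j\le n$, the series~$\iota_j\bG_n$ and~$\iota_j\bF$ are strictly conjugate over~$B$.
\end{enumerate}
\end{prop}
\begin{proof}
These properties hold for $n=0$.
Let $n\ge1$ be such that~$\bG_{n-1}$ is defined, and put $N:=p^n$, $F:=\iota_n\bF$ and $G:=\iota_n\bG_{n-1}$.

\partn{1}
We first perturb~$G$ over~$\cA$.
By~(b) and Proposition~\ref{p:limit}, $G$ is in~$\cC_n$, and it satisfies $G^{\circ N}\equiv Z\md{p^c}$ and $\cR^nG\equiv\Phi_g\md{p^{n+4}}$.
Let~$\Psi$ be the strict conjugacy from~$\Phi_f$ to~$\Phi_g$.
Then $\Gamma:=\Psi\circ\cR^nF\circ\Psi^{-1}$ is also congruent to~$\Phi_g$ modulo~$p^{n+4}$.
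Lemma~\ref{l:lifting} gives~$G^*$ in $G+p^4Z^{N+1}\cA[[Z]]$ with $\pi_G\circ G^*=\Gamma\circ\pi_G$.

Since~$N$ is invertible in~$B$, there is~$h$ in $Z+Z^2B[[Z]]$ with $\pi_G\circ h=\Psi\circ\pi_F$.
Then $\pi_G\circ h\circ F=\pi_G\circ G^*\circ h$.
The series $h\circ F$ and $G^*\circ h$ have the same linear term, so they are equal.
Thus~$F$ and~$G^*$ are strictly conjugate over~$B$.

\partn{2}
Next we replace this perturbation by one defined over~$A[1/[\varpi]]$.
Put
$$ \bD:=(\bG_{n-1}^{\circ N/p}-Z)/Z \quad\text{and}\quad \delta:=\bigl(p/[\varpi]^N\bigr)^{11}. $$
By~(a), $\bD$ is in~$\mu\cS$.
By Lemma~\ref{l:powers}, $\iota_n\bD$ is~$0$ modulo~$p^{e_1}$.
Its constant term is $\Lambda_1-1$, so it is~$[\varpi^{e_1}]$ times a unit of~$\cA[[Z]]$.
Also, $\iota_n\delta$ is a unit of~$\cA$.
As $2e_1\le4$, we can write
$$ G^*=G+Z\,\iota_n(\bD^2\delta)\,y, \quad\text{with } y \text{ in } Z^N\cA[[Z]]. $$
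The series $\Delta^*:=(G^{*\circ N}-Z)/Z$ is~$0$ modulo~$p^c$ and has constant term~$\mu$.
So $x^*:=x\Delta^*/\mu$ is in $x+Z\cA[[Z]]$.
By~\eqref{e:x} we have $\cA=A+xA+x^2\cA$, and $x^2\equiv x^{*2}\md{Z}$.
Hence an induction on the degree gives
$$ y=y_0+xy_1+x^{*2}y_2, $$
with~$y_0$, $y_1$ in~$Z^NA[[Z]]$ and~$y_2$ in~$Z^N\cA[[Z]]$.
Recalling that $x=\xi/[\varpi]^3$, define
$$ \mathbf{Y}:=\delta\,\varphi^n(y_0+xy_1) \quad\text{and}\quad \bG_n:=\bG_{n-1}+Z\bD^2\mathbf{Y}. $$

\partn{3}
We check the three properties.
By construction,
\begin{equation}
\label{e:Y}
\mathbf{Y}\in p^{11}[\varpi]^{-14N}Z^NA[[Z]]\subset pZ\cS,
\end{equation}
which gives~(a).
For $j>n$, the series~$\iota_j\bD$ is in~$\cA[[Z]]$ by the induction hypothesis.
By~\eqref{e:Y}, $\iota_j\mathbf{Y}$ is~$0$ modulo~$p^{11-14/p}$, and $11-14/p\ge4$.
This gives~(b).

We have $\iota_n\bG_n\equiv G^*\md{Z^2\Delta^{*2}B[[Z]]}$.
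So~(c) holds for $j=n$, by step~1 and Lemma~\ref{l:second order}.
Let $1\le j<n$, and put $G_j:=\iota_j\bG_{n-1}$ and $\Delta_j:=(G_j^{\circ p^j}-Z)/Z$.
The series $G_j^{\circ N/p}$ is an iterate of~$G_j^{\circ p^j}$, so it is congruent to~$Z$ modulo~$Z\Delta_j$.
Thus~$\Delta_j$ divides~$\iota_j\bD$, and $\iota_j\bG_n\equiv G_j\md{Z^2\Delta_j^2B[[Z]]}$.
Now~(c) follows from Lemma~\ref{l:second order} and the induction hypothesis.
\end{proof}

\subsection{Proof of Theorem~\ref{t:D}}
\label{ss:proof D}
Exchanging~$f$ and~$g$ if necessary, assume $|b|\le1$.
Replacing~$g$ by~$g_{(b)}$ and using~\eqref{e:rescaling}, assume $b=1$.
Let~$h$ be the formal conjugacy from~$f$ to~$g$ with multiplier~$1$.
Neither condition of the theorem changes if we rescale~$f$ and~$g$ by the same nonzero element of~$\OK$.

\partn{1}
Suppose~$h$ converges.
After rescaling, it is in~$\OK[[z]]$, and we lift it to~$\bH$ in $Z+Z^2A[[Z]]$.
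If~$\bF$ is a lift of~$f$, then $\bG:=\bH\circ\bF\circ\bH^{-1}$ is a lift of~$g$.
By Proposition~\ref{p:operator}, for $n\ge2$ the series $\cR^n\iota_n\bF$ and $\cR^n\iota_n\bG$ are strictly conjugate over~$\cA$, say by~$\Psi_n$.
They converge to~$\Phi_f$ and~$\Phi_g$.
Now $\Lambda^k-1$ is a unit multiple of $k[\varpi^c]x$, and~$x$ is not a zero divisor modulo any integer power of~$p$.
So~\eqref{e:recursion} shows inductively that each coefficient of~$\Psi_n$ converges in~$\cA$.
The limit conjugates~$\Phi_f$ to~$\Phi_g$.

\partn{2}
Suppose~$\Phi_f$ and~$\Phi_g$ are strictly conjugate over~$B$.
After rescaling, they are strictly conjugate over~$\cA$ by Lemma~\ref{l:bounded}, and~$f$, $g$ have the form $\lambda zS^{p^4}$ with $S\equiv1\md{t}$.
Since~$\mu$ reduces to~$t$, there are standard lifts~$\bF$ and~$\bG_0$ congruent to~$Z$ modulo~$\mu$.
Fix $n\ge1$, and let~$\bG_n$ be given by Proposition~\ref{p:matching}.
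By~(a), the rescalings~$\bF_{(\beta)}$ and~$(\bG_n)_{(\beta)}$ are in $Z+\mu ZA[[Z]]$.
They reduce modulo~$p$ to the rescalings of~$f$ and~$g$ by~$\varpi^{14}$.
Let $Z+\sum H_kZ^{k+1}$ be the formal conjugacy between them, over the fraction field of~$A$.
By~(c) and uniqueness, $\iota_j(H_k)$ is in~$B$ for all~$k$ and all $1\le j\le n$.

We show by induction that~$H_k$ is in~$A$ for $k<p^{n+1}$.
Let $v\le n$ be the $p$-adic valuation of~$k$, and put $\xi_j:=\varphi^j(\xi)$.
Then $1+\Lambda+\cdots+\Lambda^{k-1}$ is $\xi_1\cdots\xi_v$ times a unit of~$A$.
By~\eqref{e:divided}, $a:=\xi_1\cdots\xi_vH_k$ is in~$A$.
For $1\le j\le v$ we have $\theta(\iota_j(a))=0$, because $\iota_j(\xi_j)=\xi$ and~$\iota_j(H_k)$ is in~$B$.
The kernel of $\theta\circ\iota_j$ on~$A$ is the prime ideal~$\xi_jA$.
It does not contain~$\xi_i$ for $i\neq j$, since~$\xi_i$ is the $p^i$-th cyclotomic polynomial evaluated at~$\Lambda$.
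So $\xi_1\cdots\xi_v$ divides~$a$, and~$H_k$ is in~$A$.

Reducing modulo~$p$ and using uniqueness, the coefficients of $h_{(\varpi^{14})}$ of degree at most~$p^{n+1}$ are in~$\OK$.
As~$n$ is arbitrary, $h$ converges. \qed

\subsection{Proof of parts 1 and 2 of Theorem~\ref{t:A}, and of Theorem~\ref{t:B}}
By Theorem~\ref{t:D} and Proposition~\ref{p:formal}, analytically conjugate prepared germs have the same~$m$ and~$\kappa$.
So the invariants are well defined, and we can assume all germs are prepared.
The germ~$\lambda z$ is prepared and $\Phi_{\lambda z}=\Lambda W$.
So part~1 of Theorem~\ref{t:A} follows from Theorem~\ref{t:D} and part~1 of Proposition~\ref{p:formal}.

Suppose $m(f)=m(g)<+\infty$ and $\kappa(f)=\kappa(g)$.
Then there is an isomorphism $\alpha\colon X_{\Phi_g}\to X_{\Phi_f}$ that matches the multipliers.
Since $b\mapsto b^\sharp$ is surjective, there is~$b$ in~$K^*$ with $\alpha(W)\equiv[b]W\md{W^2}$.
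By Proposition~\ref{p:formal} and Theorem~\ref{t:D}, $f$ and~$g$ are analytically conjugate.
This proves part~2.

Now take $g=f$ and $m:=m(f)$.
The automorphisms of~$X_{\Phi_f}$ over~$B$ act faithfully on~$W$ modulo~$W^2$, through the $m$-th roots of unity in~$C$.
Let~$d$ be the number of those that fix~$\kappa_{\Phi_f}$.
The same two results show that~$b$ is in~$\operatorname{Cent}(f)$ if and only if $(b^\sharp)^d=1$.
As $b\mapsto b^\sharp$ is surjective with kernel $\lambda^{\Z_p}=\overline{\lambda^{\Z}}$, Theorem~\ref{t:B} follows. \qed

\section{Proof of Theorem~\ref{t:C}}
\label{s:ramification}
We show that if~$m(f)$ is large, then high iterates of a lift of~$f$ are close to the identity, and we compare this with their reduction.

Choose $b\neq0$ in~$\OK$ such that~$f_{(b)}$ is strictly conjugate over~$\OK$ to a prepared germ~$g$.
Lift the conjugacy to~$\bH$ in $Z+Z^2A[[Z]]$, and lift~$f$ to~$\bF$ in $\Lambda Z+Z^2A[[Z]]$.
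Then $\bG:=\bH\circ\bF_{([b])}\circ\bH^{-1}$ is a lift of~$g$.
Fix an integer~$e$ with $1\le e\le m(f)$, so that $\theta(\Phi_g)\equiv W\md{W^{e+1}}$.
Let $n\ge2$ and $N:=p^n$.

By part~3 of Proposition~\ref{p:limit}, the series $\Gamma:=\theta(\cR^n\iota_n\bG)$ over~$\OC$ is congruent to~$W$ modulo $\langle p^{n+1},W^{e+1}\rangle$.
Hence
$$ \Gamma^{\circ N}/W\equiv1\md{\langle p^{2n+1},W^e\rangle}. $$
Undoing one renormalization consists of extracting a $p$-th root, substituting~$Z^p$ for~$W$, and conjugating by an integral series.
It turns a congruence of this type modulo $\langle p^{d+1},W^k\rangle$, with $d\ge2$, into one modulo $\langle p^d,Z^{pk}\rangle$.
So $G:=\theta(\iota_n\bG)$ satisfies $G^{\circ N}/Z\equiv1\md{\langle p^{n+1},Z^{eN}\rangle}$.
Put $F:=\theta(\iota_n\bF)$ and $\Delta:=F^{\circ N}/Z-1$, both in~$\OC[[Z]]$.
The rescaling of~$F$ by $(b^{1/N})^\sharp$ is strictly conjugate to~$G$ over~$\OC$.
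So the coefficients of~$\Delta$ of degree less than~$eN$ have norm at most $|p|^{n+1}|b|^{-e}$.

Fix~$r$ in~$(0,1)$, and consider the multiplicative norm $\|\sum a_kZ^k\|:=\max|a_k|r^{k/N}$.
By the above, $\|\Delta\|\le r^e$ for all large~$n$.
On the other hand, $\Delta=\Delta_-Q$, where $\Delta_-:=F^{\circ N/p}/Z-1$ and~$Q$ is in~$\OC[[Z]]$.
The constant term of~$\Delta_-$ has norm~$|p|^{e_1}$.
The reduction of~$F$ is a Frobenius twist of~$\widetilde f$, so the reduction of~$Q$ has order $i_n-i_{n-1}$.
Therefore
$$ |p|^{e_1}r^{(i_n-i_{n-1})/N}\le\|\Delta\|\le r^e $$
for all large~$n$.
Letting $n\to+\infty$ and then $r\to0$, we obtain $\liminf(i_n-i_{n-1})/p^n\ge e$.
Since $e\le m(f)$ is arbitrary, this proves the theorem. \qed

\section{Realization of invariants}
\label{s:realization}
In this section we prove part~3 of Theorem~\ref{t:A}.
It is deduced at the end from the following proposition.

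\begin{prop}
\label{p:realization}
For every $\ell\ge1$ there is an integer~$L$ with the following property.
For every polynomial~$U$ in $1+p^LW\cA[W]$, there is a prepared germ~$f$ such that~$\Phi_f$ is strictly conjugate over~$\cA$ to a series congruent to $\Lambda WU(W)^{p^2}$ modulo~$W^{\ell+2}$.
\end{prop}

The proof is by successive approximation, based on the next lemma.
We use the following remark: if $H\equiv Z\md{p^r}$ and $F\equiv G\md{p^d}$, with all three in~$Z\cA[[Z]]$ and $r>0$, then
\begin{equation}
\label{e:small conjugacy}
H\circ F\circ H^{-1}-H\circ G\circ H^{-1}\equiv F-G\md{p^{d+r}}.
\end{equation}

\begin{lemm}
\label{l:variation}
Let~$f$ be $L$-prepared, $P$ in $1+\varpi z\OK[[z]]$, and $s\ge L$ an integer.
Let~$\mathbf{P}$ in $1+ZA[[Z]]$ reduce to~$P$, and put $P_j:=\iota_j\mathbf{P}$.
Then $g:=fP^{p^s}$ is $L$-prepared, and
$$ \Phi_g^2\equiv\Phi_f^2\cdot P_2^{p^s}\md{p^{s+1}}. $$
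\end{lemm}
\begin{proof}
Let~$\bF$ be a standard lift of~$f$, so that $\bF\mathbf{P}^{p^s}$ is one of~$g$.
Put $n:=s-L+2$, $F_n:=\iota_n\bF$ and $Y:=P_2^{p^L}$.
Since $P_2^{p^2}\equiv1\md{p}$, we have $Y\equiv1\md{p^{L-1}}$.
Since $P_n^{p^{n-2}}\equiv P_2(Z^{p^{n-2}})\md{p}$, the following congruence holds for $i=0$:
\begin{equation}
\label{e:variation}
\cR^i\bigl(F_nP_n^{p^s}\bigr)\equiv\cR^iF_n\cdot Y\bigl(Z^{p^{n-2-i}}\bigr)^{p^i}\md{p^{L+1+i}}.
\end{equation}
Suppose it holds for some $i<n-2$, and write its right side as $F\cdot y(Z^p)$, with $F:=\cR^iF_n$.
Then $y\equiv1\md{p^{L-1+i}}$.
By part~1 of Proposition~\ref{p:limit}, $F$ is congruent modulo~$p^L$ to an element of~$\cC_{n-i}$ that commutes with~$\zeta Z$.
So $H_F\equiv Z\md{p^{L-1}}$.
By~\eqref{e:small conjugacy},
$$ G:=H_F^{-1}\circ\bigl(\widehat F\cdot y(Z^p)\bigr)\circ H_F\equiv F\cdot y(Z^p)\md{p^{2L-2+i}}, $$
and $2L-2\ge L+1$.
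Part~2 of Proposition~\ref{p:operator} gives $\cR G=\cR F\cdot y^p$, and part~1 then gives~\eqref{e:variation} for $i+1$.
For $i=n-2$ the modulus is~$p^{s+1}$, and the lemma follows from part~2 of Proposition~\ref{p:limit}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:realization}]
We compute with maps modulo~$Z^{p^2\ell+2}$.
We write~$O(1)$ for quantities bounded in terms of~$p$ and~$\ell$ only, and take~$L$ large with respect to them.
Put $F^*:=\Lambda_2ZU(Z^{p^2})$.
For $s\ge L$ we construct $L$-prepared germs~$f_s$ and polynomials $h_s=Z+\cdots$ over~$\cA$ such that
$$ h_s\circ\Phi_{f_s}^2\circ h_s^{-1}\equiv F^*\md{p^s} \quad\text{and}\quad h_{s+1}\equiv h_s\md{p^{s-O(1)}}. $$
Start with $f_L:=\lambda z$ and $h_L:=Z$.
Given~$f_s$ and~$h_s$, note that $h_s\equiv Z$ and $\Phi_{f_s}^2\equiv\Lambda_2Z$ modulo~$p^{L-O(1)}$.
Write
$$ F^*-h_s\circ\Phi_{f_s}^2\circ h_s^{-1}=\Lambda_2Z\,y, \quad\text{with } y=\sum_{k=1}^{p^2\ell}y_kZ^k \text{ and } y_k \text{ in } p^s\cA. $$

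Let~$Q$ in $1+p^2W\OC[W]$ be the truncation in degree~$\ell$ of $\exp\bigl(p^{2-s}\sum_j\theta(y_{p^2j})W^j\bigr)$.
Since~$C$ is algebraically closed, $Q=\prod_i(1-b_i^\sharp W)$ with~$b_i$ in~$\OK$.
The polynomial $P:=\prod_i(1-b_iz)$ is~$1$ modulo~$\varpi$, because $Q\equiv1\md{p}$.
Take $\mathbf{P}:=\prod_i(1-[b_i]Z)$.
The coefficient of~$Z^{p^2j}$ in~$\log P_2$ is $-\sum_i[b_i]^j/(p^2j)$.
Its image under~$\theta$ is~$p^{-2}$ times the coefficient of~$W^j$ in~$\log Q$, which makes it $p^{-s}\theta(y_{p^2j})$.
So $y-p^s\log P_2$ has coefficients in~$p^{s-O(1)}\cA$, and those of degree divisible by~$p^2$ are in~$p^{s-O(1)}x\cA$.

Now $\Lambda_2^k-1$ divides~$p$ in~$\cA$ if $p^2\nmid k$, and it is a unit multiple of $j[\varpi^c]x$ if $k=p^2j$.
So there is~$u$ in $p^{s-O(1)}Z\cA[Z]$ with
$$ u(\Lambda_2Z)-u(Z)=y-p^s\log P_2. $$
Put $f_{s+1}:=f_sP^{p^s}$ and $h_{s+1}:=(Z+Zu)\circ h_s$.
We have $P_2^{p^s}\equiv1+p^s\log P_2\md{p^{2s-O(1)}}$.
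By Lemma~\ref{l:variation} and~\eqref{e:small conjugacy}, replacing~$f_s$ by~$f_{s+1}$ adds $\Lambda_2Z\,p^s\log P_2$ to $h_s\circ\Phi_{f_s}^2\circ h_s^{-1}$.
Conjugating by $Z+Zu$ then adds $\Lambda_2Z(u(\Lambda_2Z)-u(Z))$.
The errors are~$0$ modulo~$p^{s+1}$ or modulo~$p^{s+L-O(1)}$.
This completes the induction.

The germs~$f_s$ converge $z$-adically to an $L$-prepared germ~$f$, and the~$h_s$ converge to some~$h$.
Each~$f/f_s$ is the $p^s$-th power of a series in $1+\varpi z\OK[[z]]$.
So~$\Phi_{f_s}^2$ converges to~$\Phi_f^2$ by Lemma~\ref{l:variation}, and
$$ h\circ\Phi_f^2\circ h^{-1}\equiv F^*\md{Z^{p^2\ell+2}}. $$
Since $\cR^2F^*=\Lambda WU^{p^2}$, the proposition follows from part~3 of Proposition~\ref{p:operator}.
\end{proof}

\begin{proof}[Proof of part~3 of Theorem~\ref{t:A}]
Choose~$y$ in $1+WB[W]$ with $y(\mu^{1/m})=(1-\kappa)/(m\mu)$.
Then
$$ \Phi^*:=W\bigl(1+(\mu-W^m)y(W)\bigr) $$
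has $m(\Phi^*)=m$, and its fixed point~$\mu^{1/m}$ has multiplier~$\kappa$.
Write $\Phi^*=\Lambda WV^{p^2}$, with~$V$ in $1+WB[[W]]$.
Let $\ell'>2m+\ell$, and approximate~$V$ modulo $\langle\mu,W\rangle^{\ell'}$ by a polynomial~$U$ in $1+WA[1/p][W]$.
After rescaling by a power of~$p$, Proposition~\ref{p:realization} applies to~$U$, with~$\ell'$ in place of~$\ell$.
We obtain a germ~$f$ such that~$\Phi_f$ is conjugate over~$B$ to a series~$\Phi$ with $\Delta_\Phi\equiv\Delta_{\Phi^*}\md{\langle\mu,W\rangle^{\ell'}}$.
In particular $m(f)=m$.
The derivative of~$\Delta_\Phi$ at~$\mu^{1/m}$ has valuation $m-1$ in~$B_m$.
So by Hensel's lemma~$\Phi$ has a fixed point congruent to~$\mu^{1/m}$ modulo~$\fm_m^{\ell'-m+1}$.
Its multiplier is congruent to~$\kappa$ modulo~$\fm_m^{\ell'-m}$, and hence modulo~$\fm_m^\ell$.
\end{proof}

\begin{thebibliography}{MRR04}

\bibitem[Col79]{Col}
R.~Coleman, \emph{Division values in local fields}, Invent. Math. \textbf{53} (1979), 91--116.

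\bibitem[FF18]{FF}
L.~Fargues and J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque \textbf{406} (2018).

\bibitem[Fon94]{Fon}
J.-M. Fontaine, \emph{Le corps des p\'eriodes $p$-adiques}, Ast\'erisque \textbf{223} (1994), 59--111.

\bibitem[Her87]{Her}
M.~Herman, \emph{Recent results and some open questions on Siegel's linearization theorem of germs of complex analytic diffeomorphisms of $\mathbb{C}^n$ near a fixed point}, VIIIth International Congress on Mathematical Physics, World Scientific, 1987, 138--184.

\bibitem[HY83]{HY}
M.~Herman and J.-C. Yoccoz, \emph{Generalizations of some theorems of small divisors to non-Archimedean fields}, Lecture Notes in Math. \textbf{1007}, Springer, 1983, 408--447.

\bibitem[JS07]{JS}
A.~Jenkins and S.~Spallone, \emph{A $p$-adic approach to local analytic dynamics: analytic flows and analytic maps tangent to the identity}, arXiv:0712.0963.

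\bibitem[Lin04]{Lin04}
K.-O. Lindahl, \emph{On Siegel's linearization theorem for fields of prime characteristic}, Nonlinearity \textbf{17} (2004), 745--763.

\bibitem[Lin10]{Lin10}
K.-O. Lindahl, \emph{Divergence and convergence of conjugacies in non-Archimedean dynamics}, Contemp. Math. \textbf{508} (2010), 89--109.

\bibitem[LRL16]{LRL}
K.-O. Lindahl and J.~Rivera-Letelier, \emph{Optimal cycles in ultrametric dynamics and minimally ramified power series}, Compos. Math. \textbf{152} (2016), 187--222; arXiv:1311.4478.

\bibitem[Lub95]{Lub}
J.~Lubin, \emph{Sen's theorem on iteration of power series}, Proc. Amer. Math. Soc. \textbf{123} (1995), 63--66.

\bibitem[MRR04]{MRR}
P.~Marde\v{s}i\'c, R.~Roussarie and C.~Rousseau, \emph{Modulus of analytic classification for unfoldings of generic parabolic diffeomorphisms}, Mosc. Math. J. \textbf{4} (2004), 455--502.

\bibitem[PM95]{Per95}
R.~P\'erez-Marco, \emph{Uncountable number of symmetries for non-linearisable holomorphic dynamics}, Invent. Math. \textbf{119} (1995), 67--127.

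\bibitem[PM01]{Per01}
R.~P\'erez-Marco, \emph{Total convergence or general divergence in small divisors}, Comm. Math. Phys. \textbf{223} (2001), 451--464.

\bibitem[Ren20]{Ren}
R.~Ren, \emph{Non-linearizability of power series over complete non-Archimedean fields of positive characteristic}, arXiv:2001.11601.

\bibitem[Rib08]{Rib}
J.~Rib\'on, \emph{Formal classification of unfoldings of parabolic diffeomorphisms}, Ergodic Theory Dynam. Systems \textbf{28} (2008), 1323--1365.

\bibitem[RL03]{Riv}
J.~Rivera-Letelier, \emph{Dynamique des fonctions rationnelles sur des corps locaux}, Ast\'erisque \textbf{287} (2003), 147--230.

\bibitem[Rug13]{Rug}
M.~Ruggiero, \emph{Classification of one-dimensional superattracting germs in positive characteristic}, arXiv:1304.5601.

\bibitem[Win04]{Win}
J.-P. Wintenberger, \emph{Automorphismes des corps locaux de caract\'eristique~$p$}, J. Th\'eor. Nombres Bordeaux \textbf{16} (2004), 429--456.

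\bibitem[Yoc95]{Yoc}
J.-C. Yoccoz, \emph{Th\'eor\`eme de Siegel, nombres de Bruno et polyn\^omes quadratiques}, Ast\'erisque \textbf{231} (1995), 3--88.

\end{thebibliography}

\end{document}
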